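\documentclass[12pt]{article}
\usepackage[total={6in,9in}]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}[thm]{Claim}
\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\vol}{vol}
\newcommand{\ve}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}\ }

\begin{document}
\title{Linear arboricity of polynomially dense graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Linear Arboricity Conjecture of Akiyama, Exoo and Harary asks for a partition of the edges of any graph $G$ into $\lceil(\Delta(G)+1)/2\rceil$ linear forests. We prove it for all large $n$-vertex graphs with $\Delta(G)\ge n^{1-\alpha}$, where $\alpha>0$ is an absolute constant. Nothing is assumed about expansion or minimum degree. On the way, we show that regular bipartite expanders of even and at least polylogarithmic degree have Hamilton decompositions.
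\end{abstract}

\section{Introduction}

All graphs are finite, and they are simple unless we call them multigraphs. A graph is a \emph{linear forest} if each of its components is a path. Following Harary~\cite{Har}, we write $\la(G)$ for the least number of linear forests that partition $E(G)$, and call it the \emph{linear arboricity} of $G$. Counting edges at a vertex gives $\la(G)\ge\lceil\Delta(G)/2\rceil$, and counting all edges gives $\la(G)\ge\lceil(\Delta(G)+1)/2\rceil$ for nonempty regular $G$. Akiyama, Exoo and Harary~\cite{AEH} predicted in 1980 that the second number is always enough.

\begin{conj}[Linear Arboricity Conjecture]\label{conj}
For all graphs $G$, we have $\la(G)\le\lceil(\Delta(G)+1)/2\rceil$.
\end{conj}

Alon~\cite{Alon} proved that $\la(G)\le(1+o(1))\Delta/2$, where $\Delta=\Delta(G)$. His error term was reduced by Alon and Spencer~\cite{AS}, by Ferber, Fox and Jain~\cite{FFJ}, and by Lang and Postle~\cite{LP}, who reached $O(\sqrt\Delta\log^4\Delta)$. For $n$-vertex graphs, Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{CDG} obtained $\la(G)\le\Delta/2+O(\log n)$. To our knowledge this is the best general bound even when $\Delta\ge n/10$.

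Exact results have needed more structure. Dragani\'c and Krivelevich~\cite{DK} recently settled the conjecture for $G_{n,p}$ in the whole range of $p$. Glock, K\"uhn and Osthus~\cite{GKO} proved it for large regular graphs of degree at least $\lfloor(n-1)/2\rfloor$, using the Hamilton decomposition theorem of K\"uhn and Osthus~\cite{KO13,KO14}. The result closest to ours is due to Gao and Shan. An $n$-vertex graph is a \emph{robust $(\nu,\tau)$-expander} if, for every set $S$ of between $\tau n$ and $(1-\tau)n$ vertices, at least $|S|+\nu n$ vertices have $\nu n$ or more neighbors in $S$.

\begin{thm}[\cite{GS}]\label{thm:GS}
Given $\beta>0$, there is $\tau>0$ such that, for each $\nu>0$, Conjecture~\ref{conj} holds for all sufficiently large $n$-vertex robust $(\nu,\tau)$-expanders with minimum degree at least $\beta n$.
\end{thm}

We remove both the expansion and the minimum degree hypotheses, and we allow the density to tend to zero polynomially.

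\begin{thm}\label{thm:main}
There are $\alpha>0$ and $n_0\in\mathbb N$ such that every graph $G$ on $n\ge n_0$ vertices with $\Delta(G)\ge n^{1-\alpha}$ satisfies $\la(G)\le\lceil(\Delta(G)+1)/2\rceil$.
\end{thm}

In this range, Theorem~\ref{thm:main} determines $\la(G)$ whenever $\Delta(G)$ is odd or $G$ is regular. It also bears on the conjecture of Magnant and Martin~\cite{MM} that the vertices of a $d$-regular graph can be partitioned into at most $n/(d+1)$ paths. Gruslys and Letzter~\cite{GL} proved this for $d=\Omega(n)$, and $2n/(d+1)$ paths always suffice~\cite{CDG}. For odd $d$, the largest of $(d+1)/2$ linear forests decomposing a $d$-regular graph has at least $n-n/(d+1)$ edges, which gives the following.

\begin{coro}
If $n\ge n_0$ and $d\ge n^{1-\alpha}$ is odd, then the vertices of every $d$-regular graph on $n$ vertices can be partitioned into at most $n/(d+1)$ paths.
\end{coro}

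The theorem of K\"uhn and Osthus requires linear degree, so we replace it by a new decomposition result, Theorem~\ref{thm:ham}. The following is a special case; $\lambda$-expanders are defined in Section~\ref{sec:exp}.

\begin{thm}\label{thm:bip}
There is a constant $C$ such that, for large $n$, every $d$-regular bipartite $\lambda$-expander on $n$ vertices with $d$ even and $d\ge(\lambda^{-1}\log n)^C$ has a Hamilton decomposition.
\end{thm}

Brada\v c and Janzer~\cite{BJ} proved that graphs of this kind contain a Hamilton cycle. Approximate Hamilton decompositions of sparse pseudorandom graphs were found in~\cite{DKL}.

We do not prove Conjecture~\ref{conj} in full. Our argument splits a regular graph into $O(n/\Delta)$ expanders, and it needs this number to be at most a small power of $\Delta$.

Several ingredients come from earlier work. Building cycles from matchings between random vertex classes goes back to Alon~\cite{Alon}; see also~\cite{FFJ}. Partitions of dense regular graphs into expanders were used in~\cite{KLOS,GL}, fictive edges in~\cite{CKLOT}, and exchanges of edges between $2$-factors in~\cite{KO13}. Our switches adapt the zigzag path absorber (see~\cite{Mon}) and the comparison gadgets of~\cite{HMMP}. We embed them by random walks, as is done for absorbers in~\cite{BJ}.

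Section~2 collects the tools. In Section~3 we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:ham}, which is proved in Section~4.

\section{Notation and Preliminaries}

Let $[k]=\{1,\dots,k\}$. For a function $f$ and a set $S$, let $f(S)=\sum_{v\in S}f(v)$. A function on the vertices of a bipartite graph with parts $A,B$ is \emph{balanced} if $f(A)=f(B)$. We write $H[A,B]$ for the subgraph of $H$ formed by the edges between $A$ and $B$, and $e_H(A,B)$ for their number. A loop contributes $2$ to the degree.

Our hierarchies are polynomial: $a\ll b$ means $a\le b^C$ for a sufficiently large absolute constant $C$, and the constants are chosen from right to left. Constants hidden in $O(\cdot)$ are absolute. The integer $n$ is always large. An event holds \emph{with high probability} (whp) if it fails with probability $n^{-\omega(1)}$, and we intersect polynomially many such events without comment. By \emph{Chernoff's bound} we mean the usual Chernoff--Hoeffding inequalities. These include the versions for sampling without replacement and for bounded terms whose conditional expectations have a bounded sum.

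\subsection{Colorings and regular supergraphs}

Call a $k$-edge-coloring of a multigraph \emph{fair} if each color appears between $2\lfloor d(v)/2k\rfloor$ and $2\lceil d(v)/2k\rceil$ times at each vertex $v$. The next lemma is classical.

\begin{lem}\label{lem:fair}
Let $k\in\mathbb N$.
\begin{enumerate}[(a)]
\item Every bipartite multigraph has a $k$-edge-coloring in which each color appears $\lfloor d(v)/k\rfloor$ or $\lceil d(v)/k\rceil$ times at each vertex $v$.
\item Every multigraph has a fair $k$-edge-coloring.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), split each vertex into vertices of degree $k$ and at most one of smaller degree, and apply K\"onig's theorem. For (b), orient the edges so that indegree and outdegree differ by at most one at each vertex. Separate each vertex into an in-copy and an out-copy, and apply (a).
\end{proof}

\begin{thm}[Haxell~\cite{Hax}]\label{thm:hax}
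Let $J\ge3\Delta(H)$, and let $V(H)$ be partitioned into blocks of size at most $J$. Then $H$ has a proper vertex coloring with $J$ colors in which no block contains two vertices of the same color.
\end{thm}

\begin{lem}\label{lem:reg}
If $G$ has $n$ vertices and $\Delta(G)\le d\le n$, then $G$ is a subgraph of a $d$-regular graph on $4n+2$ vertices.
\end{lem}
\begin{proof}
Add vertices $w_0,\dots,w_n$. Join each $v\in V(G)$ to $d-d_G(v)$ of them, using them in cyclic order. For some $0\le e\le d$, each $w_i$ now lacks $e$ or $e+1$ edges. Take a second copy of this graph, with added vertices $w'_i$. Join $w_i$ to $w'_{i+1},\dots,w'_{i+e}$, with indices modulo $n+1$, and also to $w'_i$ if it lacks $e+1$ edges.
\end{proof}

\subsection{Expanders}\label{sec:exp}

For $S\subseteq V(H)$, let $\vol_H(S)$ be the sum of the degrees in $S$, and let $\partial_H(S)=e_H(S,V(H)\setminus S)$. For $0<\lambda\le1$, we call $H$ a \emph{$\lambda$-expander} if it has no isolated vertex and
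\[
\partial_H(S)\ge\lambda\min\{\vol_H(S),\vol_H(V(H)\setminus S)\}\quad\text{for all }S\subseteq V(H).
\]

\begin{lem}\label{lem:stab}
Let $H$ be a $\lambda$-expander and let $K\ge1$.
\begin{enumerate}[(a)]
\item If vertices and edges are deleted so that each remaining vertex loses at most a $\lambda/2$ fraction of its edges, then the result is a $\lambda/2$-expander.
\item Let $H'\supseteq H$ have no isolated vertex. Suppose that $d_{H'}(v)\le Kd_H(v)$ for $v\in V(H)$, and that every other vertex sends at least a $1/K$ fraction of its edges to $V(H)$. Then $H'$ is a $\lambda/(3K^2)$-expander.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), let $S$ be the side of smaller $H$-volume in a cut of the new graph. Then $\partial_H(S)\ge\lambda\vol_H(S)$, and at most $\lambda\vol_H(S)/2$ of these edges are lost.

For (b), let $S\subseteq V(H')$. We may assume that $S_0=S\cap V(H)$ has at most half of the volume of $H$. Then $\vol_{H'}(S_0)\le K\partial_{H'}(S)/\lambda$. Counting edges from $S\setminus S_0$ to $V(H)$ gives $\vol_{H'}(S\setminus S_0)\le K(\partial_{H'}(S)+\vol_{H'}(S_0))$. Hence $\vol_{H'}(S)\le3K^2\partial_{H'}(S)/\lambda$.
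\end{proof}

Let $H$ be a bipartite $\lambda$-expander with parts $A,B$. For $v\in A$ and $x\in\mathbb R^B$, let $\mathcal E_v(x)=\sum_{u\in N(v)}(x_u-\bar x_v)^2$, where $\bar x_v$ is the mean of $x$ on $N(v)$. If $x$ is the indicator of $T\subseteq B$, then $\mathcal E_v(x)$ lies between $\frac12$ and $1$ times $\min\{e(v,T),e(v,B\setminus T)\}$. The sum of these minima is the least value of $\partial_H(S)$ with $S\cap B=T$. So the two-step random walk on $B$ has conductance at least $\lambda/2$, and Cheeger's inequality~\cite{SJ} gives
\begin{equation}\label{eq:gap}
\sum_{v\in A}\mathcal E_v(x)\ge\frac{\lambda^2}{8}\sum_{u\in B}d(u)x_u^2\qquad\text{whenever }\sum_{u\in B}d(u)x_u=0.
\end{equation}
This also holds for multigraphs, with neighbors counted with multiplicity.

We use the matrix Chernoff bound~\cite{Tro} in the following form. Take a sum of independent positive semidefinite matrices of order at most $n$ and norm at most $R$. If its expectation has least eigenvalue at least $\mu$, then the sum has least eigenvalue at least $\mu/2$ with probability at least $1-ne^{-\mu/(8R)}$.

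\begin{lem}\label{lem:sample}
Let $H$ be a $\lambda$-expander on at most $n$ vertices. Let $K,b\ge1$ and $0<p\le1$, and suppose that $z:=p\lambda^2\delta(H)/b\ge\log^2n$. Each of the following holds with probability $1-e^{-\Omega(z)}$.
\begin{enumerate}[(a)]
\item If edges are kept independently, with probabilities between $p$ and $Kp$, then the result is a $\lambda/(4K)$-expander.
\item Let $H$ be bipartite with parts $A,B$, and let $A$ be partitioned into blocks of size at most $b$. Let $X_v\in[0,1]$, for $v\in A$, be random variables with mean at least $p$, such that different blocks are independent. Put $A'=\{v:X_v>0\}$. If every $u\in B$ has between $1$ and $Kp\,d(u)$ neighbors in $A'$, then $H[A',B]$ is a $\lambda^2/(65K)$-expander.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A set $S$ with at most half of the volume has $\partial_H(S)\ge\lambda\delta(H)|S|$. By Chernoff's bound and a union bound, each such set keeps at least $p\partial_H(S)/2$ of its boundary edges, and each vertex $v$ keeps at most $2Kp\,d(v)$ edges.

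(b) The sum of $X_v\mathcal E_v(x)$ over one block is at most $(b/\delta(H))\sum_ud(u)x_u^2$. Apply the matrix Chernoff bound on the subspace $\sum_ud(u)x_u=0$. It shows that \eqref{eq:gap} holds with $\sum_vX_v\mathcal E_v(x)$ on the left and with $p\lambda^2/16$ in place of $\lambda^2/8$.

Let $H'=H[A',B]$ and $S\subseteq V(H')$. We may assume that $T=S\cap B$ satisfies $\vol_H(T)\le\vol_H(B\setminus T)$. Taking for $x$ the indicator of $T$ minus a constant, we get
\[
\partial_{H'}(S)\ge\frac{p\lambda^2}{32}\vol_H(T)\ge\frac{\lambda^2}{32K}\vol_{H'}(T).
\]
The claim follows, since $\vol_{H'}(S)\le\partial_{H'}(S)+2\vol_{H'}(T)$.
\end{proof}

\subsection{Prescribing degrees}

\begin{lem}\label{lem:factor}
Let $H$ be a bipartite $\lambda$-expander and let $0<\theta\le1/2$. If $g$ is a balanced integer function with $g(v)=(1\pm\lambda)\theta d(v)$ for all $v$, then $H$ has a spanning subgraph with degree function $g$.
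\end{lem}
\begin{proof}
Let $b=g-\theta d$ on the part $A$, and $b=\theta d-g$ on the part $B$. Then $b(V(H))=0$, so $|b(S)|\le\theta\partial(S)$ for all $S$. By the max-flow min-cut theorem, there is a flow with net outflow $b$ and absolute value at most $\theta$ on each edge. Give each edge the weight $\theta$ plus its flow from $A$ to $B$. These weights lie in $[0,1]$ and sum to $g(v)$ at each $v$. As $H$ is bipartite, there is also an integral solution.
\end{proof}

\begin{lem}\label{lem:redis}
Let $H_1,\dots,H_M$ be edge-disjoint bipartite $\lambda$-expanders with the same parts. Let $\zeta\le\lambda/100$, and let $h$ be a function on the vertices with $\zeta h\ge1$. Let $f_1,\dots,f_M$ be balanced integer functions with $\sum_jf_j=\sum_jd_{H_j}$, and suppose that all $f_j$ and $d_{H_j}$ are $(1\pm\zeta)h$. Then the edges can be redistributed so that each $H_j$ has degree function $f_j$, and each $H_j$ changes in $O(\zeta h(v)/\lambda)$ edges at each vertex $v$.
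\end{lem}
\begin{proof}
Put $\theta=10\zeta/\lambda$, and round $\theta d_{H_1}$ to a balanced integer function $g$. The function $d_{H_j}-f_j+g$ is within $4\zeta h$ of $\theta d_{H_j}$. So by Lemma~\ref{lem:factor} we can remove from $H_j$ a subgraph with these degrees. The removed edges form a graph with degree function $Mg$. By Lemma~\ref{lem:fair}(a), it splits into $M$ graphs with degree function $g$. Return one of them to each $H_j$.
\end{proof}

In one fixed partition of the vertices, the numbers of neighbors that a vertex has in the classes cannot be changed. The next lemma shows that they can be prescribed exactly if the edges are shared between two crossing partitions.

\begin{lem}\label{lem:two}
Let $1/a,1/b\ll\zeta\ll1/t,\lambda$. Let $G$ be the edge-disjoint union of bipartite graphs $G_1,G_2$ with parts $A,B$. Let $A$ be partitioned into cells $C_{xy}$, where $x,y\in[t]$, and put $A^1_x=\bigcup_yC_{xy}$ and $A^2_y=\bigcup_xC_{xy}$. Suppose that each $G_i[C_{xy},B]$ is a $\lambda$-expander with degrees $(1\pm\zeta)a$ in $C_{xy}$ and $(1\pm\zeta)b$ in $B$. Let integers $f_i(v)=(1\pm\zeta)a$ and $f_i(u,x)=(1\pm\zeta)tb$ be given for $v\in A$, $u\in B$, $i\in[2]$ and $x\in[t]$, with
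\[
f_1(v)+f_2(v)=d_G(v),\qquad\sum_{i,x}f_i(u,x)=d_G(u),\qquad f_i(A^i_x)=\sum_{u\in B}f_i(u,x).
\]
Then, by moving an $O(t^2\zeta/\lambda)$ fraction of the edges at each vertex between $G_1$ and $G_2$, we can achieve $d_{G_i}(v)=f_i(v)$ and $e_{G_i}(u,A^i_x)=f_i(u,x)$ for all $v,u,i,x$.
\end{lem}
\begin{proof}
For each cell, choose integers $m_u(x,y)$, for $u\in B$, that differ by at most one and have sum $f_1(C_{xy})$. They are $(1\pm O(\zeta))b$. Put
\[
\rho_u(x)=f_1(u,x)-\sum_ym_u(x,y),\qquad\rho'_u(y)=e_G(u,A^2_y)-f_2(u,y)-\sum_xm_u(x,y).
\]
These numbers are $O(t\zeta b)$. The second hypothesis on $f$ gives $\sum_x\rho_u(x)=\sum_y\rho'_u(y)=:\tau_u$. The other two give $\sum_u\rho_u(x)=\sum_u\rho'_u(y)=0$.

In the matrix $m_u$, add $\rho_u(x)$ to each entry $(x,1)$, add $\rho'_u(y)$ to each entry $(1,y)$, and subtract $\tau_u$ from the entry $(1,1)$. The new matrix has row sums $f_1(u,x)$, column sums $e_G(u,A^2_y)-f_2(u,y)$, and entries $(1\pm O(t^2\zeta))b$. The sums $\sum_um_u(x,y)$ have not changed. Now apply Lemma~\ref{lem:redis} to $G_1[C_{xy},B]$ and $G_2[C_{xy},B]$ for each cell. In the first graph we ask for degree $f_1(v)$ at $v\in C_{xy}$ and degree $m_u(x,y)$ at $u\in B$.
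\end{proof}

\subsection{Hamilton decompositions through prescribed matchings}

A \emph{fictive} edge is a new edge, regarded as different from all edges of the graph at hand. It may join two vertices in the same part of a bipartite graph.

\begin{thm}\label{thm:ham}
Let $\lambda\le1/\log n$ and $1/\kappa,\beta\ll1/r\ll\lambda$. Let $H$ be a bipartite $\lambda$-expander with parts $P,Q$ and at most $n$ vertices. For each \emph{color} $c\in[\kappa]$, let $M_c$ be a matching of fictive edges with vertex set $T_c\subseteq V(H)$. Let the colors be partitioned into \emph{batches} of size $r$ or $r+1$. Suppose that:
\begin{enumerate}[(i)]
\item each vertex $v$ lies in exactly $2\kappa-d_H(v)$ of the sets $T_c$, and this number is at most $\beta\kappa$;
\item $|T_c\cap P|-|T_c\cap Q|=2(|P|-|Q|)$ for every $c$;
\item the sets $T_c$ of any one batch are pairwise disjoint, and each vertex has at most $\beta\kappa$ neighbors in their union.
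\end{enumerate}
Then $H$ decomposes into $F_1,\dots,F_\kappa$ such that each $F_c\cup M_c$ is a Hamilton cycle on $V(H)$.
\end{thm}

Theorem~\ref{thm:bip} is the case in which $\kappa=d/2$, every $M_c$ is empty, and $\lambda$ is replaced by $\lambda/\log n$.

\section{Proof of Theorem~\ref{thm:main}}

In this section, $s=\lceil n^{2\alpha}\rceil$, $\ve=s^{-4}$ and
\[
1/m\ll\delta\ll1/q\ll1/r\ll\lambda\ll1/s,
\]
where $m,1/\delta,q,r,1/\lambda$ are fixed integer powers of $s$. We choose $\alpha$ so small that $m\le n^{1/1000}$.

Let $\kappa\ge n^{0.99}$ be divisible by $q$ or by $q+1$. Let $\Gamma$ be a graph on at most $n$ vertices in which every degree is $2\kappa$ or $2\kappa-1$. The vertices of degree $2\kappa-1$ are its \emph{slots}. Suppose that $V(\Gamma)$ is partitioned into a set $Y$ and \emph{sides} $P_1,Q_1,\dots,P_p,Q_p$, where $|Y|\le6s$ and $p\le3s$. Vertices outside $Y$ are \emph{ordinary}. For $z\in Y$, fix a side $\sigma_z$ containing the largest number of neighbors of $z$. Put
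\[
X_a^+=P_a\cup Q_a\cup\{z\in Y:\sigma_z\in\{P_a,Q_a\}\}.
\]
An edge \emph{leaves} $X_a^+$ if it has exactly one end in $X_a^+$ and does not lie inside $Y$. Let $\xi_a$ be the number of such edges. We call $\Gamma$ \emph{$\kappa$-tame} if there is such a partition for which the following hold for every $a\in[p]$.
\begin{enumerate}[(T1)]
\item $\Gamma$ contains a bipartite $\lambda$-expander $H_a$ with parts $P_a,Q_a$ and minimum degree at least $(2-\sqrt\delta)\kappa$.
\item $\Gamma$ has at most $8s\kappa$ slots, and the numbers of slots in $P_a$ and in $Q_a$ differ by at most $\ve\kappa$.
\item $X_a^+$ contains at least $2\kappa-\min\{\xi_a,\ve\kappa/2\}$ slots.
\end{enumerate}

We reduce Theorem~\ref{thm:main} to the following statement.

\begin{thm}\label{thm:tame}
Every $\kappa$-tame graph $\Gamma$ satisfies $\la(\Gamma)\le\kappa$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:tame}]
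Let $k=\lceil(\Delta(G)+1)/2\rceil$ and $d=2k-1$. By Lemma~\ref{lem:reg}, we may assume that $G$ is $d$-regular and that its order $n$ is at most $sd$. Write $k=\kappa_1+\dots+\kappa_m$, where $\kappa_1$ is divisible by $q+1$, the other terms are divisible by $q$, and all terms are $k/m\pm2q^2$. It suffices to decompose $G$ into $\kappa_\gamma$-tame graphs $\Gamma_\gamma$, for $\gamma\in[m]$.

In this proof, \emph{expanding} means being an $s^{-O(1)}$-expander. The exponents that arise do not depend on the other parameters, so expanding graphs are $\lambda$-expanders.

\step{Step 1: Cores.}
Consider the partitions $X_1,\dots,X_p$ of $V(G)$ into sets of size at least $d/3$. Call an edge between different sets a \emph{cross edge}. Choose the partition to minimize the number of cross edges minus $pd^2/s^6$. Then $p\le3s$, and comparison with the trivial partition shows that there are at most $3d^2/s^5$ cross edges. Each vertex of $X_a$ is in at least $2k-|X_a|$ cross edges, so
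\begin{equation}\label{eq:size}
|X_a|\ge2k-9d/s^5.
\end{equation}

Let $S\subseteq X_a$ with $|S|\le|X_a|/2$. If $|S|\ge d/3$, then $e_G(S,X_a\setminus S)\ge d^2/s^6\ge d|S|/s^7$, as otherwise we could split $X_a$. If $|S|<d/3$, then $S$ sends at least as many edges to $X_a\setminus S$ as to any other $X_b$, as otherwise we could move $S$. In this case $e_G(S,X_a\setminus S)\ge d|S|/(5s)$.

Let $(A_a,B_a)$ be a maximum cut of $G[X_a]$, and call $K_a=G[A_a,B_a]$ a \emph{core}. It contains at least half of the edges between $S$ and $X_a\setminus S$, since otherwise exchanging the sides of the vertices of $S$ would enlarge the cut. Thus $K_a$ is expanding and has minimum degree at least $d/(10s)$.

\step{Step 2: Roles.}
We call the sets $A_a,B_a$ \emph{roles}, and say that $A_a$ and $B_a$ are \emph{opposite}. The role containing a vertex is its \emph{home}.

Put each edge into a set $L$ independently with probability $\delta$. Whp $L$ contains a $(1\pm\frac12)\delta$ fraction of each of the following sets: the edges at a vertex, the core edges at a vertex, and the cross edges meeting a set $X_a$ with $|X_a|<2k$. Fix such an $L$.

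Declare the core edges outside $L$ to be \emph{working}. In such an edge, each end \emph{plays} its home. Next, suppose that some vertex $v$ has at least $\delta d$ edges to a role $\rho$ that are neither in $L$ nor working. Declare all of them working. In these edges $v$ plays the role opposite to $\rho$, which is not its home, and the other ends play their home $\rho$. Repeat this as long as possible. The edges that are not working are \emph{loose}, and each vertex is in at most $7s\delta d$ of them.

Let $d(v,\rho)$ count the working edges in which $v$ plays $\rho$. This number is $0$ or at least $\delta d$, and it is at least $d/(20s)$ when $\rho$ is the home of $v$. The ends of a working edge play opposite roles, so
\begin{equation}\label{eq:bal}
\sum_vd(v,A_a)=\sum_vd(v,B_a).
\end{equation}

\step{Step 3: A preliminary split.}
Form $G^+$ by adding, for each $a$, a vertex $z_a$ joined to all of $X_a$. The new edges count as loose. Every vertex of $G$ has degree $2k$ in $G^+$.

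Contract each role to a single vertex, keeping loops. From each class of $e$ parallel edges or loops, give $2\lfloor e/2k\rfloor$ edges to each of $k$ colors. Color the remaining edges fairly, using Lemma~\ref{lem:fair}(b). The whole coloring is then fair, and each color receives $O(s^2)$ edges in the second round.

Put $\kappa'_\gamma=\lceil(1-\delta)\kappa_\gamma\rceil$ and $\pi_\gamma=\kappa'_\gamma/k$. Choose disjoint sets of $\kappa'_1,\dots,\kappa'_m$ colors uniformly at random. Also permute the edges within each parallel class uniformly at random. Let $G_\gamma\subseteq G^+$ consist of the edges whose colors are in the $\gamma$th set. Then:
\begin{enumerate}[(R1)]
\item the degrees in $G_\gamma$ of the vertices with home $\rho$ sum to exactly $2\kappa'_\gamma|\rho|$;
\item for any fixed edge set $E$ with weights in $[0,1]$, whp the weight of $E\cap E(G_\gamma)$ is $\pi_\gamma$ times the weight of $E$, up to an error of $n^{0.1}\sqrt{n+|E|}$.
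\end{enumerate}
Here (R1) holds by fairness. For (R2), apply Chernoff's bound first to the number of edges that $G_\gamma$ receives from each class, and then to the permutations. Fix an outcome in which (R2) holds for all the sets to which we apply it below.

\step{Step 4: One role for almost every vertex.}
We do this step independently for each $\gamma$, and omit the index $\gamma$ from $\kappa,\kappa',\pi$ and from the objects defined here.

Let $f_0(v,\rho)$ be the number of working edges of $G_\gamma$ in which $v$ plays $\rho$, with $2\kappa'-d_{G_\gamma}(v)$ added when $\rho$ is the home of $v$. Let $w(v)=\sum_\rho f_0(v,\rho)$. This is $2\kappa'$ minus the number of loose edges of $G_\gamma$ at $v$. By (R2) and (R1),
\begin{gather}
f_0(v,\rho)=(1\pm n^{-0.3})\pi\,d(v,\rho),\qquad w(v)=(1-O(s\delta))2\kappa,\label{eq:f0}\\
\sum_vf_0(v,A_a)=\sum_vf_0(v,B_a).\label{eq:f0bal}
\end{gather}

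Consider a nonnegative integer array $f$ with rows indexed by vertices and columns by roles. Call a vertex \emph{pure} if its row has exactly one nonzero entry. Given a vertex set $U$, consider the nonnegative real arrays that agree with $f$ outside the rows of $U$, vanish where $f$ does, and have the same row and column sums as $f$. They form a face of a transportation polytope. Its extreme points are integral, and their supports in the rows of $U$ are forests. So in each extreme point, fewer than $6s$ vertices of $U$ are impure. To \emph{round $f$ on $U$} is to replace $f$ by a random extreme point with expectation $f$.

Split the roles into at most $2\sqrt n$ \emph{blocks} in total, each of size at most $\sqrt n$. Round $f_0$ independently on each block, obtaining $f_1$. The set $Z$ of impure vertices of $f_1$ has size at most $n^{0.6}$. Round $f_1$ on $Z$, obtaining $f$. Let $Y$ be the set of impure vertices of $f$, so that $|Y|\le6s$. Let $P_a$ and $Q_a$ be the sets of pure vertices whose nonzero entry is in column $A_a$ and $B_a$, respectively. A pure vertex is \emph{at home} if this column is its home.

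The array $f$ has row sums $w$ and satisfies \eqref{eq:f0bal}. For any fixed coefficients $g(v,\rho)\in[0,3/\delta]$, Chernoff's bound applied to the blocks shows that whp
\begin{equation}\label{eq:conc}
\sum_{v,\rho}g(v,\rho)\frac{f(v,\rho)}{w(v)}=\sum_{v,\rho}g(v,\rho)\frac{f_0(v,\rho)}{w(v)}\pm n^{0.8}.
\end{equation}
Indeed, the rows of $Z$ contribute at most $n^{0.7}$ to such a sum, for $f$ as well as for $f_1$.

\begin{claim}\label{cl:home}
Whp the working core edges between the vertices of $X_a\setminus Z$ that are at home form an expanding graph $K'_a$. Moreover, each vertex of $X_a$ sends at least $d/(10^3s^2)$ working core edges to $V(K'_a)$.
\end{claim}
\begin{proof}
If $\rho$ is the home of $v$, then $f_1(v,\rho)/w(v)$ has mean at least $1/(30s)$. So the second statement follows from \eqref{eq:conc}. The graph $K_a-L$ is expanding by Lemma~\ref{lem:stab}(a). Apply Lemma~\ref{lem:sample}(b) to these random variables, with $b=\sqrt n$ and $K=1/p=30s$, first on $A_a$ and then on $B_a$. Finally delete $Z$, using Lemma~\ref{lem:stab}(a).
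\end{proof}

\step{Step 5: Redistributing the working edges.}
When $d(v,\rho)>0$, let
\[
x_\gamma(v,\rho)=f(v,\rho)/f_0(v,\rho)+n^{-0.1},
\]
using the arrays for $\gamma$. This is at most $3/\delta$. Let $e=uv$ be a working edge whose ends play $\rho_u$ and $\rho_v$. Put $p_\gamma(e)=0$ if $u,v$ are in the same block or are both in $Z$. Otherwise put
\[
p_\gamma(e)=(1+\delta/2)\,\pi_\gamma\,x_\gamma(u,\rho_u)\,x_\gamma(v,\rho_v).
\]

Condition on $f_1$. If at most one of $u,v$ is in $Z$, then at most one of the two rows is still random, and its mean is its row in $f_1$. Since different blocks are independent, $\mathbb Ep_\gamma(e)\le(1+\delta/2)\pi_\gamma(1+n^{-0.1})^2$. Hence $\sum_\gamma p_\gamma(e)$ has mean at most $1-\delta/3$. Its terms are independent and are $O(\delta^{-2}/m)$, so whp it is at most $1$ for every $e$. Fix the arrays so that this holds, together with Claim~\ref{cl:home} and all instances of \eqref{eq:conc} that we use. Now \emph{offer} each working edge $e$, independently, to at most one index, choosing $\gamma$ with probability $p_\gamma(e)$.

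Fix $\gamma$. Let $d'(u,\rho)$ count the edges offered to $\gamma$ in which $u$ plays $\rho$, and whose other end is pure and plays the role of its nonzero entry. By \eqref{eq:conc}, the sum of $x_\gamma(v,\rho_v)$ over the other ends $v$ of the eligible edges is $(1\pm n^{-0.09})d(u,\rho)$. So by \eqref{eq:f0} and Chernoff's bound, whp
\begin{equation}\label{eq:offer}
d'(u,\rho)=(1+\delta/2)(1\pm n^{-0.05})\big(f(u,\rho)+n^{-0.1}f_0(u,\rho)\big).
\end{equation}
For each $z\in Y$ and each $\rho$, \emph{keep} $f(z,\rho)$ of the edges counted by $d'(z,\rho)$.

Let $O_a$ be the graph of offered edges between $P_a$ and $Q_a$ whose ends play $A_a$ and $B_a$, respectively. By \eqref{eq:offer}, its degrees are $(1+\delta/2)(1\pm n^{-0.04})w(v)$. An edge of $K'_a$ is offered with probability between $\pi$ and $O(s^2\pi)$. So whp the offered part of $K'_a$ is expanding, by Lemma~\ref{lem:sample}(a). Whp every vertex of $O_a$ also sends at least $\kappa/s^3$ edges of $O_a$ to $V(K'_a)$. For a vertex at home, this follows from Claim~\ref{cl:home}, and the edges can be taken to be core edges. For any other vertex, all its neighbors in $O_a$ are at home. By Lemma~\ref{lem:stab}(b), $O_a$ is expanding.

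For $v\in P_a\cup Q_a$, let $w'(v)$ be $w(v)$ minus the number of kept edges at $v$. The function $w'$ is balanced, because $f$ satisfies \eqref{eq:f0bal}. By Lemma~\ref{lem:factor} with $\theta=\delta/(2+\delta)$, we can delete edges from $O_a$ to obtain a graph $H_a$ with degree function $w'$. It is expanding by Lemma~\ref{lem:stab}(a).

Give to $\gamma$ the loose edges of $G_\gamma$, the kept edges, and the graphs $H_a$. Each vertex of $G$ is in exactly $2\kappa'_\gamma$ of these edges. After doing this for all $\gamma$, the rest of $G^+$ has degree $2k_0$ at each vertex of $G$, where $k_0=k-\sum_\gamma\kappa'_\gamma$. Color the rest fairly with $k_0$ colors, and give $\kappa_\gamma-\kappa'_\gamma$ of these colors to $\gamma$. Let $\Gamma_\gamma$ consist of the edges of $G$ given to $\gamma$. Its degrees are $2\kappa_\gamma$ or $2\kappa_\gamma-1$, and $v\in X_a$ is a slot exactly when $z_av$ was given to $\gamma$.

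\step{Step 6: Each $\Gamma_\gamma$ is tame.}
Property (T1) follows from \eqref{eq:f0}.

In both fair colorings, each color appears between $2\lfloor|X_a|/2k\rfloor$ and $2\lceil|X_a|/2k\rceil$ times at $z_a$. So each color supplies at most $n/k+2p\le8s$ slots, and the second coloring supplies at most $8s\delta\kappa$ slots of $\Gamma_\gamma$. Let $U$ be $V(G)$ or one of the sets $X_b$. Apply \eqref{eq:conc} to the slots in $U$ that come from $G_\gamma$, and then use \eqref{eq:f0} and (R2). We find that the number of slots in $U\cap P_a$ is
\begin{equation}\label{eq:slots}
\pi\sum_{v\in U}d(v,A_a)/d\pm O(s^2\delta\kappa),
\end{equation}
and likewise for $Q_a$ and $B_a$. With $U=V(G)$ and \eqref{eq:bal}, this gives (T2).

Now take $U=X_a$. A working edge in which a vertex of $X_a$ plays neither $A_a$ nor $B_a$ is a cross edge. So by \eqref{eq:size} and \eqref{eq:slots}, the number of slots in $X_a^+$ is at least
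\[
\pi(2k-12d/s^5)-O(s^2\delta\kappa)\ge2\kappa-\ve\kappa/2.
\]

It remains to find $2\kappa-\xi_a$ slots in $X_a^+$. Let $j=\max\{0,2k-|X_a|\}$, and let $W$ be the symmetric difference of $X_a$ and $X_a^+$. If $j=0$, then every color appears at least twice at $z_a$. If $j>0$, then every color appears at most twice at $z_a$, which has degree $2k-j$. In both cases $X_a$ contains at least $2\kappa-j$ slots. So it suffices to show that $\xi_a\ge j+|W|$.

By (R2) and \eqref{eq:conc}, every vertex is joined by at least $\delta\kappa/s^3$ loose core edges of $G_\gamma$ to vertices at home. Vertices at home are not in $W$. So for a vertex of $W$ all these edges leave $X_a^+$, and
\[
\xi_a\ge\delta\kappa|W|/s^3\ge2|W|.
\]
If $j>0$, then at least $jk$ cross edges meet $X_a$. By the choice of $L$ and (R2), at least $\delta j\kappa/4$ of them are loose edges of $G_\gamma$. Each of these leaves $X_a^+$, meets $W$, or lies inside $Y$. Therefore
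\[
\delta j\kappa/4\le\xi_a+2\kappa|W|+|Y|^2\le(1+2s^3/\delta)\xi_a+36s^2,
\]
which gives $\xi_a\ge2j$. This proves (T3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
We assume that $q$ divides $\kappa$; the other case is the same with $q+1$ in place of $q$. Put $J=\kappa/q$ and $\beta=q^{-1/2}$.

An edge of $\Gamma$ is \emph{outer} if it is in no $H_a$. By (T1), an ordinary vertex is in at most $\sqrt\delta\kappa$ outer edges. For each $a$, mark $\min\{\xi_a,\lfloor\ve\kappa\rfloor\}$ of the edges leaving $X_a^+$ as \emph{special}. For a set $E$ of outer edges, let $\operatorname{im}_a(E)$ be its number of ends in $P_a$ minus its number of ends in $Q_a$. Counting degrees shows that
\begin{equation}\label{eq:im}
\operatorname{im}_a(\text{all outer edges})=2\kappa(|P_a|-|Q_a|)+\#\{\text{slots in }Q_a\}-\#\{\text{slots in }P_a\}.
\end{equation}
We shall color the outer edges and the slots with $\kappa$ colors, and then apply Theorem~\ref{thm:ham} to each $H_a$.

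\step{Step 1: Separating the outer edges.}
An \emph{item} is an outer edge or a slot in $Y$, so there are exactly $2\kappa$ items at each $z\in Y$. The slots in $Y$ and the edges inside $Y$ are \emph{rare}. The \emph{type} of any other item records whether it is special and, for each end, which vertex of $Y$ it is or which side contains it. There are $O(s^2)$ types and $O(s^2)$ rare items. We partition the items into sets $E_1,\dots,E_J$ such that:
\begin{enumerate}[(a)]
\item each $E_i$ has exactly $2q$ items at each vertex of $Y$, at most one item at each ordinary vertex, and at most one rare item;
\item each $E_i$ receives a $1/J$ fraction of each type, up to an error of $2$.
\end{enumerate}

First place the rare items in different sets. Then treat the vertices $z\in Y$ in turn. List the items at $z$, starting with the rare ones and continuing type by type, and cut the list into $2q$ blocks of size $J$. Assign each block bijectively to $E_1,\dots,E_J$, keeping the rare items where they are and never covering an ordinary vertex twice in one set. This is possible by Hall's theorem: each item is excluded from at most $6s$ sets, and each set excludes at most $12sq$ items of the block.

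For the items with two ordinary ends, form a graph in which two items are adjacent if they share an end. Add $J$ \emph{label} vertices. Join label $i$ to each item that has an end already covered in $E_i$. The maximum degree is $O(sq\sqrt\delta\kappa)\le J/3$. Let the labels form one block, and cut each type into blocks of size $J$ and at most one smaller block. Apply Theorem~\ref{thm:hax}, and put into $E_i$ the items that have the color of label $i$. Now (a) and (b) hold.

\step{Step 2: Coloring the items.}
Give each $E_i$ its own $q$ colors, and split these into batches of size $r$ or $r+1$. Fix $i$. By (b), $E_i$ has at most $4s\ve q$ special edges.

From each nonspecial type with two ordinary ends, give the same even number of edges of $E_i$ to each of the $q$ colors, uniformly at random, so that fewer than $2q$ are left. Let $E_i'$ be the set of edges colored in this way. Then $2q$ divides $\operatorname{im}_a(E_i')$.

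From the remaining items of $E_i$, build a multigraph $R$. Its vertices are the sides, the vertices of $Y$, and a new vertex $\omega$.
\begin{itemize}
\item A nonspecial edge is represented by its image when the sides are contracted.
\item A slot $z\in Y$ is represented by an edge $z\omega$.
\item A special edge with an end $z\in Y$ is represented by an edge $z\sigma_z$.
\item The other special edges are omitted.
\end{itemize}
By \eqref{eq:im}, (T2) and (b), the equation
\[
d_R(P_a)-d_R(Q_a)=2q(|P_a|-|Q_a|)-\operatorname{im}_a(E_i')
\]
holds up to an error of $10s\ve q$. Make it exact by adding at most that many edges from $\omega$ to $P_a$ or $Q_a$. Then add edges $P_aQ_a$ until both degrees are divisible by $2q$. Now $d_R(\omega)=O(q/s^2)$.

Color $R$ fairly with the $q$ colors. Each color appears exactly twice at each vertex of $Y$, and at most twice at $\omega$. Call a color \emph{clean} if it does not appear at $\omega$. All but $O(q/s^2)$ of the colors are clean.

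By the choice of $\sigma_z$ and (b), there are at least $q/(4s)$ edges $z\sigma_z$ in $R$, and they carry at least $q/(8s)$ colors. Since $E_i$ has only $O(q/s^3)$ special edges, we can permute colors among parallel edges so that the special edges represented in $R$ get distinct clean colors. Give further distinct clean colors to the omitted special edges. Finally, discard the added edges and let each item take the color of its representative.

Let $C_c$ be the set of outer edges of color $c$, and put
\[
b_{a,c}=\operatorname{im}_a(C_c)-2(|P_a|-|Q_a|).
\]
For a color with no special edge, $b_{a,c}$ is accounted for by the discarded edges at $\omega$. For a color with a special edge, $b_{a,c}$ is accounted for by that edge. Thus:
\begin{enumerate}[(C1)]
\item $|b_{a,c}|\le2$ for all $a,c$, and $|b_{a,c}|\le1$ if a slot in $Y$ has color $c$;
\item the special edges have distinct colors, and no slot in $Y$ has one of these colors;
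\item $|b_{a,c}|=1$ if $c$ is the color of a special edge leaving $X_a^+$.
\end{enumerate}

Let $U$ be the set of slots, or the neighborhood of a vertex in some $H_a$. An edge of $E_i'$ goes to a given batch with probability at most $(r+1)/q$, and $|E_i\setminus E_i'|=O(s^2q)$. So by (a) and Chernoff's bound, we may assume for all such $U$ that:
\begin{enumerate}[(C4)]
\item the outer edges of any one batch cover at most $O(r|U|/q)+n^{0.6}\le\beta\kappa/2$ vertices of $U$.
\end{enumerate}

\step{Step 3: Coloring the ordinary slots.}
Fix $a$. Say that $c$ is \emph{anchored} if some slot $z\in Y\cap X_a^+$ has color $c$ and $C_c$ contains an edge from $z$ to $P_a\cup Q_a$. Let color $c$ \emph{request} slots as follows:
\begin{itemize}
\item $b_{a,c}$ slots in $Q_a$, if $b_{a,c}>0$;
\item $|b_{a,c}|$ slots in $P_a$, if $b_{a,c}<0$;
\item one slot in each of $P_a$ and $Q_a$, if $b_{a,c}=0$ and $c$ is not anchored.
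\end{itemize}

We claim that there are no more requests than slots in $P_a\cup Q_a$. Each color makes at most two requests. By (C2) and (C3), at least $\min\{\xi_a,\lfloor\ve\kappa\rfloor\}$ colors make only one. If $\xi_a>\lfloor\ve\kappa\rfloor$, then the claim follows from (T3), since $|Y|\le6s$.

Otherwise, all edges leaving $X_a^+$ are special. Suppose that a slot $z\in Y\cap X_a^+$ has color $c$. The other item of color $c$ at $z$ is not rare by (a), and not special by (C2). So $c$ is anchored, and by (C1) it makes at most one request. Hence the number of requests plus the number of slots in $Y\cap X_a^+$ is at most $2\kappa-\xi_a$. The claim again follows from (T3).

By \eqref{eq:im}, the number of requests in $Q_a$ minus the number in $P_a$ equals the corresponding difference for slots. So the two sides have the same nonnegative number of spare slots. Add that many pairs of requests, one in $P_a$ and one in $Q_a$, spreading the pairs evenly over the colors. Each color now makes $O(s)$ requests, and each side has as many requests as slots. This number is at least $\kappa/2$, by (T2) and (T3).

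A slot and a request are \emph{incompatible} if the slot is covered by an outer edge in the batch of the request. A slot is incompatible with $O(rs\sqrt\delta\kappa)$ requests. By (C4), a request is incompatible with at most $\beta\kappa/2$ slots. So Hall's theorem gives a compatible bijection on each side. Give each slot the color of its request.

\step{Step 4: Completing the forests.}
Let $T_{a,c}$ be the set of vertices in $P_a\cup Q_a$ that are slots of color $c$ or are covered by $C_c$. For each $a$, these sets satisfy (i)--(iii) of Theorem~\ref{thm:ham} in $H_a$. Indeed, (i) follows from (T1), (ii) from the choice of requests, and (iii) from (a), compatibility and (C4). In particular, $|T_{a,c}|$ is even.

Add to $C_c$ a temporary perfect matching on each $T_{a,c}$. The vertices of degree one are now exactly the slots of color $c$. Pair them up by fictive edges, and call the resulting $2$-regular multigraph $K_c$.

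Treat $a=1,\dots,p$ in turn. For each $c$, delete from $K_c$ the temporary matching on $T_{a,c}$. This leaves some cycles, together with paths that join the vertices of $T_{a,c}$ in pairs. Let $M_c$ be this pairing. Apply Theorem~\ref{thm:ham} to $H_a$, and add $F_c$ to $K_c$. Then $K_c$ is again $2$-regular, and one of its cycles contains all of $P_a\cup Q_a$. Vertices that were on a common cycle remain on a common cycle.

At the end, every edge of $\Gamma$ lies in exactly one $K_c$. No cycle of $K_c$ is formed by edges of $\Gamma$ inside $Y$, by (a). A cycle that meets $P_a\cup Q_a$ contains all of it. Since $c$ received a slot in $P_a\cup Q_a$ or is anchored there, this cycle contains a slot of color $c$, and hence a fictive edge. So deleting the fictive edges leaves $\kappa$ linear forests that decompose $\Gamma$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ham}}

Choose $\ell,1/\eta,t,1/\zeta$ to be fixed powers of $1/\lambda$, rounded to integers, with
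\[
1/r\ll\zeta\ll1/t\ll\eta\ll1/\ell\ll\lambda.
\]
In this section, \emph{expanding} means being a $\lambda^{O(1)}$-expander. The exponents that arise do not depend on the parameters just chosen.

\step{Step 1: Reduction to one batch.}
Call the vertices in the sets $T_c$ of a batch its \emph{terminals}. Assign each edge of $H$ independently to a batch, choosing batch $I$ with probability $|I|/\kappa$. By Lemma~\ref{lem:sample}(a) and Chernoff's bound, whp the graph $H_I$ of each batch is expanding and has degrees $(1\pm r^{-1/3})2r$. In $H_I$, the expected number of common neighbors of two vertices is less than $1$, and so is the expected number of terminal neighbors of a vertex. Whp all these numbers are at most $r^{2/3}$.

By (i), (ii) and Lemma~\ref{lem:redis}, we can make the degrees in $H_I$ equal to $2|I|-1$ at its terminals and to $2|I|$ elsewhere. This changes at most $r^{3/4}$ edges of $H_I$ at each vertex, so $H_I$ is still expanding by Lemma~\ref{lem:stab}.

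It suffices to decompose each $H_I$. Fix $I$, and write $H$ for $H_I$ and $r$ for $|I|$. By (i) and (iii) there are at most $\beta|V(H)|$ terminals. By (ii), $|P|$ and $|Q|$ differ by at most this number. Also $|V(H)|\ge\kappa$. So we can greedily choose a set $R$ of at most $\beta|V(H)|+2t^2$ vertices such that:
\begin{itemize}
\item no vertex of $R$ is a terminal or is adjacent to one;
\item any two vertices of $R$ are at distance at least $5$;
\item $A=P\setminus R$ and $B=Q\setminus R$ have the same size $N$, and $t^2$ divides $N$.
\end{itemize}
For each $v\in R$, split the $2r$ neighbors of $v$ into $r$ pairs, and add one pair to each $M_c$ as a fictive edge. Then delete $R$. A solution for the new graph gives one for the old graph, by replacing each new fictive edge with the path through its vertex $v$.

The new graph, still called $H$, is expanding. Its degrees are $2r-1$ at terminals and $2r$ elsewhere. The sets $T_c$ are disjoint, and $|T_c\cap A|=|T_c\cap B|$ by (ii). There are at most $N/r$ terminals. A vertex is within distance two of at most one vertex of $R$, so by the bound on common neighbors it has at most $r^{4/5}$ terminal neighbors.

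\step{Step 2: Patterns.}
Let $\mathcal K$ be the complete bipartite graph on symbols $\mathsf A_1,\dots,\mathsf A_t$ and $\mathsf B_1,\dots,\mathsf B_t$. We give each color a Hamilton cycle of $\mathcal K$, called its \emph{pattern}.

Split the colors into four \emph{families} of size $r/4\pm1$, indexed by $(i,j)\in[2]^2$. Split each family into \emph{teams} of two or three colors. Order each team cyclically, and write $c'$ for the successor of $c$.

Put $h=2\ell-1$ and $L=\lceil3\eta^{-1}\log n\rceil$. For each color $c$ and each $\sigma\in[L]$, choose a cycle
\[
\mathsf a\,\mathsf u_1\cdots\mathsf u_h\,\mathsf b\,\mathsf v_h\cdots\mathsf v_1\,\mathsf a
\]
in $\mathcal K$, where $\mathsf a$ is one of the symbols $\mathsf A_x$. From it form two paths in $\mathcal K$:
\begin{align*}
\text{the $\sigma$th \emph{active segment} of }c:&\quad\mathsf a\,\mathsf v_1\sim\mathsf u_1\,\mathsf u_2\sim\mathsf v_2\,\mathsf v_3\sim\mathsf u_3\cdots\mathsf b,\\
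\text{the $\sigma$th \emph{passive segment} of }c':&\quad\mathsf a\,\mathsf u_1\sim\mathsf v_1\,\mathsf v_2\sim\mathsf u_2\,\mathsf u_3\sim\mathsf v_3\cdots\mathsf b.
\end{align*}
Each $\sim$ stands for a path of length $2\ell$ through further symbols. The two segments use complementary perfect matchings of the cycle.

The \emph{window} of $c$ is a path in $\mathcal K$. It starts with an edge $\mathsf A_x\mathsf B_y$, called the \emph{entry} of $c$. It then runs through the $L$ active segments and the $L$ passive segments of $c$, with one further symbol between consecutive segments. Within a team, all symbols are chosen to be different, except for those shared as described. This is possible because a window has $O(L\ell^2)\le\eta t/10$ edges. Extend each window to a Hamilton cycle of $\mathcal K$.

Finally, independently for each team, permute the symbols on each side of $\mathcal K$ uniformly at random. Put $D=r/(2t)$. By Chernoff's bound, we may assume that in each family $(i,j)$, every edge $\mathsf A_x\mathsf B_y$ lies in $D^{ij}_{xy}=(1\pm\zeta)D$ patterns and in at most $\eta D$ windows.

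\step{Step 3: Regular pairs.}
We give each vertex a pair of labels in $[t]^2$. A \emph{cell} is the set of vertices of $A$, or of $B$, with a given pair of labels. For $i\in[2]$, the \emph{class} $A^i_x$ consists of the vertices of $A$ whose $i$th label is $x$. The classes $B^j_y$ are defined likewise.

If $c$ has entry $\mathsf A_x\mathsf B_y$, then label $T_c\cap A$ by $(x,x)$ and $T_c\cap B$ by $(y,y)$. Fill each cell up to size $N/t^2$ uniformly at random with the other vertices. Also put each edge independently into one of four graphs $H^{ij}$, uniformly at random.

Let $A'$ be $A$, a class in $A$, or a cell in $A$, and let $B'\subseteq B$ be of one of the same three kinds. We claim that whp every $H^{ij}[A',B']$ is expanding, with degrees $(1\pm\zeta)r|B'|/(2N)$ in $A'$ and $(1\pm\zeta)r|A'|/(2N)$ in $B'$.

To see this, first suppose that the nonterminals choose cells independently, with probabilities proportional to the numbers of free places. These probabilities are $(1\pm\zeta^2)/t^2$, so the degrees follow from Chernoff's bound. For expansion, apply Lemma~\ref{lem:sample}(a) and delete the terminals by Lemma~\ref{lem:stab}(a). Then apply Lemma~\ref{lem:sample}(b) to each part in turn, and restore the terminals by Lemma~\ref{lem:stab}(b). The failure probability is at most $e^{-\sqrt r}$. The required cell sizes are the most likely ones, so they occur with probability at least $(N+1)^{-2t^2}$. Conditioning on them gives the claim.

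\begin{claim}\label{cl:regular}
The edges can be redistributed among the graphs $H^{ij}$ so that each $H^{ij}[A^i_x,B^j_y]$ is expanding and has the following degrees: $D^{ij}_{xy}-1$ at the terminals of those colors in family $(i,j)$ whose entry is $\mathsf A_x\mathsf B_y$, and $D^{ij}_{xy}$ at all other vertices.
\end{claim}
\begin{proof}
Denote the required degrees by $f^{ij}(v,y)$ for $v\in A$, and by $f^{ij}(u,x)$ for $u\in B$. They are balanced on each pair $A^i_x,B^j_y$. Each pattern has two edges at each symbol, so the required degrees at a vertex sum to its degree in $H$.

Apply Lemma~\ref{lem:two} to $G_i=H^{i1}\cup H^{i2}$, with $O(\zeta)$ in place of $\zeta$, with $a=r$ and $b=r/t^2$, and with
\[
f_i(v)=\sum_{j,y}f^{ij}(v,y),\qquad f_i(u,x)=\sum_jf^{ij}(u,x).
\]
Put each edge that moves into $G_i$ into $H^{i1}$.

Next, for each $i$ and $x$, apply Lemma~\ref{lem:two} to $H^{i1}[A^i_x,B]$ and $H^{i2}[A^i_x,B]$, with the two parts exchanged. This time we use the cells of $B$, the parameters $a=D$ and $b=D/t$, and $\zeta^{1/2}$ in place of $\zeta$. The targets are $f_j(u)=f^{ij}(u,x)$ and $f_j(v,y)=f^{ij}(v,y)$. They have the correct sums by the first application. That application moved so few edges that the hypotheses on degrees and expansion still hold, by Lemma~\ref{lem:stab}.

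In total, at most $\zeta^{1/3}r$ edges move at each vertex. So the final graphs are expanding, again by Lemma~\ref{lem:stab}.
\end{proof}

From now on we treat one family $(i,j)$, and identify $\mathsf A_x,\mathsf B_y$ with the classes $A^i_x,B^j_y$. Each class has size $N'=N/t$. For each color $c$ in the family, add a perfect matching of \emph{dummy} edges between $T_c\cap A$ and $T_c\cap B$. Every edge $\mathsf A_x\mathsf B_y$ of $\mathcal K$ now corresponds to a $D^{ij}_{xy}$-regular expanding multigraph $G_{xy}$. We shall give each color a perfect matching of $G_{xy}$ for every edge $\mathsf A_x\mathsf B_y$ of its pattern.

\step{Step 4: Filling the windows.}
An edge is \emph{used} once it has a color, and the dummy edges are used from the start. In this step, a color only receives edges of $G_{xy}$ when $\mathsf A_x\mathsf B_y$ is in its window, and these edges form a matching. So at all times, each vertex is in at most $\eta D$ used edges of each $G_{xy}$.

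Call a subset of a class \emph{$\mu$-sparse} if each vertex sends at most $\mu D$ edges to it in each $G_{xy}$. Lemma~\ref{lem:stab}(a), followed by Lemma~\ref{lem:factor} with $g=1$ and $\theta=1/D^{ij}_{xy}$, gives the following.
\begin{enumerate}[(M)]
\item If $10^4\eta$-sparse sets of equal size are deleted from $\mathsf A_x$ and $\mathsf B_y$, then the unused edges in the rest of $G_{xy}$ contain a perfect matching.
\end{enumerate}

\begin{claim}\label{cl:link}
Let $V_0\cdots V_{2\ell}$ be a path in $\mathcal K$, and let $\eta\le\mu\le200\eta$. Let $\{x_1,\dots,x_p\}\subseteq V_0$ and $\{y_1,\dots,y_p\}\subseteq V_{2\ell}$ be $\mu$-sparse sets of size $p$. Then there are vertex-disjoint paths of unused edges from $x_i$ to $y_i$, for $i\in[p]$, that pass through $V_1,\dots,V_{2\ell-1}$ in order and meet each $V_j$ in a $50\mu$-sparse set.
\end{claim}
\begin{proof}
Consider the random walk that moves along these classes in either direction. Its transition matrices are doubly stochastic. By \eqref{eq:gap} and $1/\ell\ll\lambda\le1/\log n$, after $\ell$ or more steps it is at each vertex of the current class with probability $(1\pm\frac12)/N'$. Now condition the walk from $x_i$ to end at $y_i$. Then each possible first half is at most $3$ times as likely as for the free walk from $x_i$. The same holds for the reversed second half and the free walk from $y_i$.

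Choose the paths in turn. The $i$th is this conditioned walk, further conditioned to avoid the used edges and the earlier paths. Stop if the chosen vertices in some $V_j$ cease to be $50\mu$-sparse. Until then, one step of a free walk hits a used edge or an earlier path with probability at most $60\mu$. So the second conditioning is on an event of probability at least $1-360\ell\mu\ge1/2$.

Let $1\le j\le\ell$, and let $P_j$ be the $j$-step transition matrix from $V_0$. Given the past, the $i$th path contains $z\in V_j$ with probability at most $6P_j(x_i,z)$. Sparseness gives $\sum_iP_1(x_i,z)\le2\mu$ for all $z\in V_1$. By double stochasticity, the same bound holds for $P_j$. So the number of edges from a fixed vertex to the chosen vertices of $V_j$ is a sum of terms of size at most $2$, whose conditional expectations total at most $24\mu D$. Whp this sum is at most $50\mu D$. The case $j>\ell$ is symmetric. Thus whp we never stop.
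\end{proof}

Treat the colors $c$ in turn. The sets $T_c\cap A$ and $T_c\cap B$ are $\eta$-sparse, so by (M) the dummy edges of $c$ extend to a perfect matching on the entry of $c$. We then move along the window of $c$. On edges of the window that lie in no segment, we use (M) with empty sets. The matchings chosen for $c$ after its entry form $N'$ disjoint paths, which we call \emph{strands}. Fix one of them as the \emph{root}.

On reaching the $\sigma$th active segment, select the root, and select every other strand independently with probability $\eta$. Let $a^1,\dots,a^p\in\mathsf a$ be the current ends of the selected strands. Whp they form a $2\eta$-sparse set. Choose distinct $b^1,\dots,b^p\in\mathsf b$ at random; whp they form a $4\eta$-sparse set. Two applications of Claim~\ref{cl:link} give vertex-disjoint cycles
\[
Z^i=a^iu^i_1\cdots u^i_hb^iv^i_h\cdots v^i_1a^i\qquad(i\in[p]),
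\]
where $u^i_j\in\mathsf u_j$ and $v^i_j\in\mathsf v_j$. These cycles meet each class in a $200\eta$-sparse set. We call them \emph{switches}. Color the edges of each $Z^i$ alternately with $c$ and $c'$, so that $a^iv^i_1$ has color $c$.

Now apply Claim~\ref{cl:link} along each path $\sim$ of the two segments, to add the following paths.
\begin{itemize}
\item In color $c'$, join $u^i_j$ to $v^i_j$ for all $i\in[p]$ and $j\in[h]$.
\item In color $c$, join $u^i_j$ to $v^i_j$ for all $i\in[p]$ and $j\ge2$. Also join $v^{i+1}_1$ to $u^i_1$ for all $i$, with superscripts modulo $p$.
\end{itemize}
Color $c$ now has $p$ disjoint paths running through its active segment, and $c'$ has $p$ disjoint paths running through its passive segment. They meet each class in a $10^4\eta$-sparse set. By (M), extend them to perfect matchings on all edges of the two segments.

The probability that some strand of $c$ is never selected is at most $n(1-\eta)^L\le n^{-2}$. So we may assume that every strand is selected at least once. After all colors have been treated, all windows are filled.

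\step{Step 5: Completing and merging the cycles.}
The unused edges of $G_{xy}$ form a regular bipartite graph. Its degree is the number of colors whose pattern contains $\mathsf A_x\mathsf B_y$ outside the window. By Lemma~\ref{lem:fair}(a), we can give one perfect matching to each of these colors.

Let $F_c$ consist of the edges of $H$ that have color $c$. Then $F_c\cup M_c$ is $2$-regular on $V(H)$. The strands of $c$ now run once around its pattern. They are $N'$ paths in $F_c$ that together cover $V(H)$.

To \emph{flip} a switch $Z^i$ built for $c$ is to exchange the colors $c$ and $c'$ on it. We examine the effect on both colors.

In color $c'$, a flip replaces a path from $a^i$ to $b^i$ by another path with the same ends and the same vertex set. So the vertex sets of the cycles of $F_{c'}\cup M_{c'}$ do not change.

In color $c$, the switch involves the edge $a^iv^i_1$ on the $i$th selected strand, and a path from $u^i_1$ to $b^i$ on the $(i+1)$st selected strand. A flip replaces them by the edge $a^iu^i_1$ and a path from $v^i_1$ to $b^i$ with the same inner vertices. If the old edge and the old path lie on different cycles of $F_c\cup M_c$, then the flip merges these two cycles. Within each color, the edges and paths involved in different switches are vertex-disjoint, so a flip leaves all other switches available.

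Go through the switches one by one, and flip a switch exactly when this merges two cycles. Vertices on a common cycle of some $F_c\cup M_c$ stay on a common cycle throughout. At the end, the strands selected at any active segment of $c$ have all their vertices on the cycle that contains the root. Every strand was selected at some segment, so $F_c\cup M_c$ is a Hamilton cycle. This completes the proof of Theorem~\ref{thm:ham}, and with it the proofs of Theorems~\ref{thm:main} and~\ref{thm:bip}.\qed

\end{document}
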